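\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\Pic{\mathrm{Pic}^0}
\def\Supp{\mathrm{Supp}\,}
\def\wt{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Core, Kodaira dimension, and universal covers]{Campana's core, Kodaira dimension, and universal covers of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

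\begin{abstract}
We prove that the core fibration of a compact K\"ahler manifold is determined by the bimeromorphic type of its universal cover. More generally, the core is functorial for nondegenerate meromorphic maps defined only on the universal cover. As an application, compact K\"ahler manifolds with bimeromorphic universal covers have the same Kodaira dimension. The proofs use the recently announced solution of the abelianity conjecture, but neither minimal models nor abundance.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much of the bimeromorphic classification of a compact K\"ahler manifold $X$ can be read off from the complex manifold $\wt X$, its universal cover, once the action of $\pi_1(X)$ has been forgotten.

The first step of that classification is the \emph{core} $c_X\colon X\dashrightarrow C(X)$ of Campana \cite{Cam04}. Its fibers are special, and its orbifold base is of general type (see \S\ref{core} for the definitions). The tangent spaces to the fibers lift to a foliation $\cC_X$ on a dense open subset of $\wt X$, which we call the \emph{core foliation}. Campana conjectures that the Kobayashi pseudometric of $X$ generically degenerates exactly along the fibers of $c_X$ \cite[\S 9]{Cam04}. The infinitesimal Kobayashi pseudometric is invariant under coverings, so the following statement is implicit in his picture.

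\begin{conjecture}\label{conjcore}
The core foliation of a compact K\"ahler manifold $X$ depends only on $\wt X$. In particular, so does the property of being special.
\end{conjecture}

\noindent The route through the Kobayashi pseudometric seems out of reach, since it requires a strong form of the Green--Griffiths--Lang conjecture.

The corresponding expectation for the Kodaira dimension is stated in \cite{Cho}:

\begin{conjecture}\label{conjkod}
Compact K\"ahler manifolds with biholomorphic universal covers have the same Kodaira dimension.
\end{conjecture}

Both statements hold when the universal cover is compact. The other classical case is $\wt X=\CC^n$. Here Campana, extending a theorem of Kobayashi and Ochiai \cite{KO}, proved that every compact K\"ahler manifold dominated by $\CC^n$ is special \cite[\S 8]{Cam04}. For $\wt X=\CC^n$, Conjecture \ref{conjkod} is a form of Iitaka's uniformization conjecture, studied in \cite{Nak, HPR}. Choblet \cite{Cho} has recently treated Conjecture \ref{conjkod} for threefolds of Kodaira dimension zero.

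We will use the solution of Campana's abelianity conjecture announced in \cite{OAI}.

\begin{theorem}[OpenAI]\label{abel}
The fundamental group of a special compact K\"ahler manifold is virtually abelian.
\end{theorem}

\noindent Combined with Campana's theorem, this settles the case $\wt X=\CC^n$. For other covers, the difficulty is that the deck group of one quotient has no evident reason to preserve the fibrations of another.

Call a meromorphic map \emph{nondegenerate} if it is a submersion at some point. The main theorem of the paper says that the core is functorial for transcendental maps of this kind.

\begin{theorem}\label{mainthm}
Let $X$ and $Y$ be compact K\"ahler manifolds, and let $\Psi\colon\wt Y\dashrightarrow X$ be a nondegenerate meromorphic map. Then $c_X\circ\Psi$ is constant along the leaves of $\cC_Y$. In particular $\dim C(Y)\geq\dim C(X)$, and $X$ is special if $Y$ is.
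\end{theorem}

Applying this to a bimeromorphic map and to its inverse gives Conjecture \ref{conjcore}.

\begin{corollary}\label{maincor}
A bimeromorphic map $\wt Y\dashrightarrow\wt X$ between the universal covers of two compact K\"ahler manifolds identifies $\cC_Y$ with $\cC_X$.
\end{corollary}

Our second result is Conjecture \ref{conjkod}, in every dimension and in bimeromorphic form.

\begin{theorem}\label{kodthm}
If $X$ and $Y$ are compact K\"ahler manifolds with bimeromorphic universal covers, then $\kappa(X)=\kappa(Y)$.
\end{theorem}

\noindent The value $-\infty$ is included. No projectivity is assumed, and no form of the non-vanishing or abundance conjectures is used.

\begin{remark}\label{dependence}
Theorem \ref{abel} is the only input that comes from a preprint, and it is applied only to fibers of the core. For Theorem \ref{mainthm} it is enough that the fundamental group of a very general fiber of $c_Y$ have virtually abelian image in $\pi_1(Y)$. By \cite[Theorem 7.8]{Cam04}, this holds if $\pi_1(Y)$ is linear over $\CC$. Moreover, Theorem \ref{abel} was proved in dimension at most three by Campana and Claudon \cite{CC14}. So all the results above are independent of \cite{OAI} when the fibers of the cores have dimension at most three, and in particular for threefolds.
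\end{remark}

The two proofs follow the same plan. A Schwarz lemma shows that certain holomorphic tensors coming from $X$ are \emph{bounded} for a metric lifted from $Y$. On an abelian cover, bounded sections of a bundle $E$ are controlled by the spaces $H^0(E\otimes P)$ with $P\in\Pic$. These twisted sections can in turn be studied through the Albanese map. Theorem \ref{mainthm} is proved in \S\ref{proofmain}, and Theorem \ref{kodthm} in \S\ref{proofkod}.

\vskip0.3truecm\noindent\textbf{Notations.}
Manifolds are connected. A \emph{fibration} is a surjective holomorphic map with connected fibers between compact K\"ahler manifolds, and a \emph{meromorphic fibration} is a map bimeromorphic to one. Meromorphic maps are understood in the sense of Remmert. A \emph{pair} $(V,\Delta)$ consists of a compact K\"ahler manifold and a $\QQ$-divisor with simple normal crossing support and coefficients in $[0,1)$. On a covering of a compact manifold, \emph{bounded} always refers to Hermitian metrics lifted from the base. The unit disc is denoted by $\DD$.

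\section{Prerequisites}

We collect the facts that we need about the core and about fibrations over tori, and then prove two analytic lemmas.

\subsection{Special manifolds and the core}\label{core}

Let $X$ be a compact K\"ahler manifold. A \emph{Bogomolov sheaf} is an invertible subsheaf $L\subset\Omega^p_X$ with $p>0$ and $\kappa(L)\geq p$. (Equality then holds, by Bogomolov's inequality.) The manifold $X$ is \emph{special} if it has no Bogomolov sheaf.

Given a fibration $f\colon X\to V$ and a pair $(X,\sum\delta_EE)$, the \emph{orbifold divisor} on $V$ is
\[
\Delta\Bigl(f,\sum\delta_EE\Bigr)=\sum_P\Bigl(1-\frac1{m_P}\Bigr)P,\qquad
m_P=\min_{f(E)=P}\ \frac{\mathrm{mult}_E(f^*P)}{1-\delta_E}.
\]
Here $P$ and $E$ run over prime divisors. We write $\Delta(f)=\Delta(f,0)$, and $L_f$ for the saturation of $f^*K_V$ in $\Omega_X^{\dim V}$. Sections of $L_f^{\otimes m}$ are pullbacks of $m$-canonical forms on $V$ with poles bounded by $m\Delta(f)$.

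The following results are proved in \cite[\S\S 1--5]{Cam04}; see also \cite{Cam11}.

\begin{theorem}[Campana]\label{campana}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item[(i)] Every meromorphic fibration of $X$ has a \emph{neat} model $f\colon X'\to V$. For such a model $(V,\Delta(f))$ is a pair, and for divisible $m$
\[
H^0(X',L_f^{\otimes m})=f^*H^0\bigl(V,m(K_V+\Delta(f))\bigr).
\]
\item[(ii)] There is a meromorphic fibration $c_X\colon X\dashrightarrow C(X)$, the \emph{core}, whose very general fiber is special and such that $K_{C(X)}+\Delta(c_X)$ is big on a neat model. It is unique up to bimeromorphic equivalence. Every fibration $a\colon X\to A$ factors through a meromorphic fibration, the \emph{relative core}, which restricts to the core of a very general fiber of $a$.
\item[(iii)] Being special is preserved by bimeromorphic maps and by finite \'etale covers. The Albanese map of a special manifold is a fibration.
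\item[(iv)] If $S$ is a very general fiber of $c_X$, then $\kappa(X)=\kappa(S)+\dim C(X)$.
\end{enumerate}
\end{theorem}

\subsection{Fibrations over tori}

The next statements are due to J.~Wang \cite{Wang} in the K\"ahler setting. They extend results known for projective varieties, for which see \cite{BP, CP, HPS}.

\begin{theorem}[Wang]\label{wang}
Let $(V,\Delta)$ be a pair, let $a\colon V\to T$ be a fibration onto a complex torus with very general fiber $G$, and let $m\geq1$.
\begin{enumerate}
\item[(i)] $\kappa(K_V+\Delta)\geq\kappa(K_G+\Delta|_G)+\kappa\bigl(T,\Delta(a,\Delta)\bigr)$.
\item[(ii)] If $\kappa(K_V+\Delta)=0$, the Albanese map of $V$ is a fibration.
\item[(iii)] The locus $V^0(mK_V)=\{P\in\Pic V\mid h^0(K_V^{\otimes m}\otimes P)>0\}$ is a finite union of torsion translates of subtori.
\item[(iv)] The Narasimhan--Simha metric on $a_*K_V^{\otimes m}$ is semipositively curved. In particular, suppose that this sheaf has rank one and is generated by $\tau$ over an open set $U\subset T$. Then on $U$ the measure $a_*|\tau|^{2/m}$ has density $e^{-u}$ with respect to Haar measure, with $u$ plurisubharmonic.
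\end{enumerate}
\end{theorem}

We will also use that a nonzero effective divisor on a torus has positive Iitaka dimension.

\subsection{Bounded sections}

The first lemma is a version of the Schwarz lemma behind \cite{KO}. If $\nu$ is a measure with a density and $\phi$ is an equidimensional holomorphic map, $\phi^*\nu$ denotes the usual pullback where $\phi$ is a local biholomorphism, and zero elsewhere. Lebesgue measure is denoted by $d\lambda$.

\begin{lemma}\label{schwarz}
Let $C\subset\PP^N$ be a projective manifold of dimension $p$, let $\nu$ be a measure on $C$ with density in $L^{1+\varepsilon}$, and let $m\geq1$. There is a constant $K$ with the following property. Let $h\colon\DD^p\to\CC^{N+1}$ be holomorphic. Suppose that $\phi=[h]$ maps $\{h\neq0\}$ to $C$, and that $|h|^{2/m}d\lambda\leq\phi^*\nu$ there. Then $|h(0)|\leq K$.
\end{lemma}

\begin{proof}
We may assume that $p>0$ and $\nu\neq0$. Let $\omega$ be the Fubini--Study form. By Ko{\l}odziej's theorem \cite{Kol}, there is a continuous $\omega$-plurisubharmonic function $v\leq0$ on $C$ with $(\omega+dd^cv)^p=c\,\nu$ for some $c>0$. The function $\psi=\log|h|^2+v\circ\phi$ is continuous and plurisubharmonic on $\{h\neq0\}$, and
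\[
(dd^c\psi)^p\geq c\,\phi^*\nu\geq c\,e^{\psi/m}d\lambda .
\]
On the polydisc $Q$ of radius $1/2$, put $\psi_0=b-2m\sum_i\log(1/4-|z_i|^2)$. There is a constant $b$, depending only on $c,m,p$, for which $(dd^c\psi_0)^p=c\,e^{\psi_0/m}d\lambda$.

The open set $O=\{\psi>\psi_0\}$ is relatively compact in $Q\cap\{h\neq0\}$. So the comparison principle \cite{BT} gives
\[
\int_O e^{\psi/m}d\lambda\leq\int_O e^{\psi_0/m}d\lambda .
\]
Hence $O$ is empty, and $\log|h(0)|^2\leq\psi_0(0)-\min v$.
\end{proof}

The second lemma is a Liouville theorem for abelian covers. See \cite{KP} for related results on periodic elliptic equations.

\begin{lemma}\label{spectral}
Let $M\to S$ be a Galois covering of a compact complex manifold with group $\Lambda\cong\ZZ^d$, and let $E$ be a holomorphic vector bundle on $S$. Let $\cB\neq0$ be a $\Lambda$-stable space of bounded holomorphic sections of $E$ over $M$, closed under locally uniform limits of uniformly bounded sequences. Let $\Sigma$ be the set of unitary characters of $\Lambda$ having a nonzero eigenvector in $\cB$. Then $\Sigma\neq\varnothing$, and $\bigcap_{\chi\in\Sigma}\ker\chi$ acts trivially on $\cB$.
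\end{lemma}

\begin{proof}
With the sup norm, $\cB$ is a Banach space on which $\Lambda$ acts by isometries. Let $\gamma\in\Lambda$, and let $\zeta$ be a point of its spectrum. The spectrum is non-empty and lies in the unit circle. So $\zeta$ is a boundary point of it, and there are $s_n\in\cB$ with $\|s_n\|=1$ and $\|\gamma s_n-\zeta s_n\|\to0$.

Since $\Lambda$ is abelian, we may translate $s_n$ so that $|s_n|\geq1/2$ at some point of a fixed compact set. By Montel's theorem, a subsequence converges to a nonzero $s\in\cB$ with $\gamma s=\zeta s$.

The $\zeta$-eigenspace of $\gamma$ satisfies the same hypotheses as $\cB$. Repeating the argument with the elements of a basis of $\Lambda$, one after another, we find $\chi\in\Sigma$ with $\chi(\gamma)=\zeta$. Thus $\Sigma\neq\varnothing$. If every $\chi\in\Sigma$ is trivial on $\gamma$, the spectrum of $\gamma$ is $\{1\}$. An invertible isometry with spectrum $\{1\}$ is the identity, by Gelfand's theorem \cite{Gel}.
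\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{proofmain}

We need a substitute for Bogomolov sheaves on non-compact manifolds.

\begin{definition}
A \emph{Bogomolov system} on a complex manifold $M$ consists of meromorphic functions $\phi_1,\dots,\phi_k$, with $k\geq1$, and a nonzero tensor
\[
\sigma=\rho\cdot(d\phi_1\wedge\dots\wedge d\phi_k)^{\otimes m},\qquad \rho\ \text{meromorphic},\quad m\geq 1,
\]
such that $\sigma,\phi_1\sigma,\dots,\phi_k\sigma$ are holomorphic sections of $(\Omega^k_M)^{\otimes m}$. If $M$ covers a compact manifold, the system is \emph{bounded} when these $k+1$ sections are.
\end{definition}

A special manifold carries no Bogomolov system. Indeed, let $L\subset\Omega^k$ be the saturated invertible subsheaf defined by $d\phi_1\wedge\dots\wedge d\phi_k$. It is a subbundle outside codimension two, so $\sigma$ and the $\phi_j\sigma$ are sections of $L^{\otimes m}$. Hence $\kappa(L)\geq k$.

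\begin{lemma}\label{bounded}
In the setting of Theorem \ref{mainthm}, assume that $p=\dim C(X)>0$. Then $\wt Y$ carries a bounded Bogomolov system whose functions $\phi_1,\dots,\phi_p$ are pulled back by $c_X\circ\Psi$ from a transcendence basis of $\CC(C(X))$.
\end{lemma}

\begin{proof}
We may assume that $c_X\colon X\to C$ is neat. Put $\Delta=\Delta(c_X)$. Since $K_C+\Delta$ is big, $C$ is projective. Choose a very ample $H$ on $C$, a divisible $m$, and a nonzero section $s$ of $m(K_C+\Delta)-H$. Let $y_0,\dots,y_N$ be a general basis of $H^0(C,H)$, and put $\sigma_j=sy_j$. The measure $\nu=(\sum|\sigma_j|^2)^{1/m}$ on $C$ has density in $L^{1+\varepsilon}$ for some $\varepsilon>0$, because $(C,\Delta)$ is a pair.

Write $\phi=c_X\circ\Psi$. By Theorem \ref{campana}(i) and Hartogs' theorem, the $\phi^*\sigma_j$ are holomorphic sections of $(\Omega^p_{\wt Y})^{\otimes m}$. They are nonzero, as $\Psi$ is nondegenerate. So $\phi^*\sigma_0$ and the functions $\phi^*(y_j/y_0)$, $1\leq j\leq p$, form a Bogomolov system.

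To see that it is bounded, lift a finite atlas of $Y$ to $\wt Y$. A general point $y\in\wt Y$ is the center of a polydisc of fixed radius in one of these charts. Restrict the $\phi^*\sigma_j$ to a coordinate $p$-plane through $y$, and let $h_j$ be their coefficients. Then $[h]=\phi$ and $|h|^{2/m}d\lambda=\phi^*\nu$ on $\{h\neq0\}$. By Lemma \ref{schwarz}, $|h(y)|$ is bounded independently of $y$. Now $\phi^*\sigma_j(y)$ is the $m$-th tensor power of a $p$-covector, and we have just bounded all the coefficients of that covector.
\end{proof}

Next, Bogomolov systems restrict to general fibers.

\begin{lemma}\label{restrict}
Let $g\colon N\to V$ be a fibration, and let $M\to N$ be a covering that carries a bounded Bogomolov system $(\sigma,\phi_1,\dots,\phi_k)$. Suppose that some $\phi_j$ is not locally constant along the fibers of $M\to V$. Then, for $x$ in a dense open subset of $M$, the connected component $M_x$ of the fiber through $x$ carries a bounded Bogomolov system.
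\end{lemma}

\begin{proof}
Let $l\geq1$ be the generic rank of $(\phi_1,\dots,\phi_k)$ along the fibers. Let $x$ lie over a regular value of $g$. Suppose also that at $x$ the $\phi_j$ are holomorphic with independent differentials, the rank along the fiber is $l$, and $\sigma\neq0$. Renumber so that $d\phi_1,\dots,d\phi_l$ are independent on $T_xM_x$. Let $w$ be local coordinates on $V$ at the image of $x$.

Over the domain of $w$, let $F\subset\Omega^k_M$ be the subbundle of forms involving at least $k-l$ of the $dw_i$. At a general point, the span of the $d\phi_j$ meets the span of the $dw_i$ in dimension $k-l$. So $\sigma$ is a section of $F^{\otimes m}$. Under the projection
\[
F\longrightarrow \Omega_V^{k-l}\otimes\Omega^l_{M/V},
\]
the form $d\phi_1\wedge\dots\wedge d\phi_k$ maps to $\beta\otimes d\phi_1\wedge\dots\wedge d\phi_l$, with $\beta(x)\neq0$.

Choose a multi-index $I$ such that $dw_I$ has a nonzero coefficient in $\beta(x)$. Taking that coefficient defines a bundle map $r\colon F|_{M_x}\to\Omega^l_{M_x}$. It is lifted from the compact fiber of $g$, so it is bounded. Then $(r^{\otimes m}\sigma,\phi_1,\dots,\phi_l)$ is the required system.
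\end{proof}

The heart of the proof is the following statement. The relative core of the Albanese map, which appears in the argument, was considered in \cite{CC16}.

\begin{proposition}\label{key}
Let $S$ be a special compact K\"ahler manifold, and let $a\colon S\to A$ be a fibration onto a torus. Then $S_a=S\times_A\wt A$ carries no bounded Bogomolov system.
\end{proposition}

\begin{proof}
We argue by induction on $\dim A$. The case $A=0$ was noted above. So let $\dim A>0$, put $\Lambda=\pi_1(A)$, and suppose that $(\sigma,\phi_1,\dots,\phi_k)$ is a bounded system on $S_a$. We will show that it descends to a smaller cover. Boundedness is preserved by pullback to a modification of $S$. So we may assume that $a$ factors as
\[
S\xrightarrow{\ c\ }V\longrightarrow A,
\]
where $c$ is a neat model of the relative core. Put $\Delta=\Delta(c)$.

\smallskip
\noindent\emph{Step 1: the system comes from $V$.}
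The very general fibers of $c$ are special. They lie in fibers of $a$, so they lift isomorphically to $S_a$. By Lemma \ref{restrict}, the $\phi_j$ are constant on them. Let $\cB$ be the space of bounded holomorphic sections of $(\Omega^k_S)^{\otimes m}$ over $S_a$ that lie in $c^*(\Omega^k_V)^{\otimes m}$ over the regular values of $c$. Then $\sigma$ and the $\phi_j\sigma$ belong to $\cB$, and Lemma \ref{spectral} applies to $\cB$.

Consider a nonzero eigenvector in $\cB$, with character $\chi$. Let $P_\chi\in\Pic A$ be the corresponding flat line bundle; we use the same symbol for its pullbacks. The smooth fibers of $c$ are compact and connected. So, over the regular values, the eigenvector is the pullback of a section $\eta_\chi$ of $(\Omega^k_V)^{\otimes m}\otimes P_\chi$. Near a general point of any prime divisor not contained in $\Supp\Delta$, the map $c$ has a local holomorphic section. Pulling back by it, and then using Hartogs' theorem, we get
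\begin{equation}\label{eta}
0\neq\eta_\chi\in H^0\bigl(V\smallsetminus\Supp\Delta,\ (\Omega^k_V)^{\otimes m}\otimes P_\chi\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 2: the Iitaka fibers of $K_V+\Delta$.}
The divisor $K_V+\Delta$ is big on the very general fiber of $V\to A$, since $c$ restricts to the core there. By Theorem \ref{wang}(i), $\kappa(K_V+\Delta)\geq0$. On the other hand $K_V+\Delta$ is not big, because $S$ is special and $\dim V>0$.

Take a log resolution $\mu\colon V'\to V$ on which the Iitaka fibration of $K_V+\Delta$ is holomorphic, and put $\Delta'=\mu_*^{-1}\Delta+(1-\varepsilon)\mathrm{Exc}(\mu)$. For small rational $\varepsilon>0$, the difference $K_{V'}+\Delta'-\mu^*(K_V+\Delta)$ is effective and exceptional. Moreover $\Supp\Delta'$ contains $\mu^{-1}(\Supp\Delta)$. So \eqref{eta} and the facts just noted remain true for $(V',\Delta')$, and we rename this pair $(V,\Delta)$.

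Let $F$ be a very general Iitaka fiber, so that $\dim F>0$ and $\kappa(K_F+\Delta|_F)=0$. By Theorem \ref{wang}(ii), its Albanese map $\alpha\colon F\to T$ is a fibration. Let $T_1$ be the identity component of the kernel of the homomorphism underlying $T\to A$. Some multiple of $K_V+\Delta$ embeds a dense Zariski open subset of $V$ relatively over $A$. Hence $K_F+\Delta|_F$ is big on the general fiber of $F\to T/T_1$. By Theorem \ref{wang}(i), that fiber is a point. Thus $\alpha$ is bimeromorphic and $T\to A$ is finite.

The image $\alpha(\Supp\Delta|_F)$ contains no divisor $D$. Indeed, $K_F$ is represented by an effective divisor containing all the $\alpha$-exceptional divisors. So we would have $K_F+\Delta|_F\geq\delta\,\alpha^*D$ for small $\delta>0$, and the Iitaka dimension would be positive. Therefore $\alpha$ identifies an open subset $F^\circ\subset F\smallsetminus\Supp\Delta$ with the complement in $T$ of an analytic set of codimension at least two.

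\smallskip
\noindent\emph{Step 3: descent.}
Let $\Lambda_0\subset\Lambda$ be the image of $\pi_1(F)$. It does not depend on the choice of the smooth fiber $F$. By Step 2, it has finite index in $\pi_1(A_0)$ for a subtorus $A_0\subset A$ of positive dimension.

Given $\chi$ as in Step 1, choose $F$ so that $\eta_\chi|_{F^\circ}\neq0$. The bundle $\Omega^1_V|_{F^\circ}$ is an extension of the trivial bundle $\Omega^1_{F^\circ}$ by the trivial conormal bundle. So $(\Omega^k_V)^{\otimes m}|_{F^\circ}$ has a filtration with trivial quotients, and $\eta_\chi$ yields a nonzero section of $P_\chi$ on $F^\circ$. This section extends to $T$. A unitary flat line bundle on $T$ with a nonzero section has trivial monodromy, so $\chi$ is trivial on $\Lambda_0$. By Lemma \ref{spectral}, $\Lambda_0$ acts trivially on $\cB$. Our system therefore descends to $S_a/\Lambda_0$.

Choose a subgroup $\Lambda'\subset\Lambda$ of finite index with $\Lambda'\cap\pi_1(A_0)=\Lambda_0$, and replace $S$ and $A$ by the corresponding \'etale covers. This does not change $S_a$, and $S$ remains special. Now $\Lambda_0=\pi_1(A_0)$, so $S_a/\Lambda_0$ is the cover attached to the fibration $S\to A/A_0$. This contradicts the inductive hypothesis.
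\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
After a modification of $Y$, we may assume that $c_Y$ is a fibration. Suppose that $c_X\circ\Psi$ is not locally constant along the fibers of $\wt Y\to C(Y)$. By Lemmas \ref{bounded} and \ref{restrict}, there are a special smooth fiber $S$ of $c_Y$ and a component $M$ of its preimage in $\wt Y$ that carries a bounded Bogomolov system.

The covering $M\to S$ is Galois, and its group is the image of $\pi_1(S)$ in $\pi_1(Y)$. By Theorem \ref{abel}, this group has a free abelian subgroup $\Lambda$ of finite index. By Theorem \ref{campana}(iii), $S'=M/\Lambda$ is special and its Albanese map $a$ is a fibration. The cover $S'_a$ is the maximal free abelian cover of $S'$, so it covers $M$. Pulling the system back to $S'_a$ contradicts Proposition \ref{key}.

Finally, $c_X\circ\Psi$ has generic rank $\dim C(X)$, and $\cC_Y$ has codimension $\dim C(Y)$. So $\dim C(X)\leq\dim C(Y)$. A manifold is special exactly when its core is a point, which gives the last assertion.
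\end{proof}

\section{Examples}

We give one family of applications and show that two natural strengthenings fail.

\subsection{Products}
Let $W$ be a projective manifold of general type, and let $Z$ be a simply connected compact K\"ahler manifold. Suppose that $Y$ is compact K\"ahler and that $\wt Y$ is bimeromorphic to $\CC^k\times\wt W\times Z$. Comparing $Y$ with the product of a torus, $W$ and $Z$, we get
\[
\dim C(Y)=\dim W+\dim C(Z),\qquad\kappa(Y)=\dim W+\kappa(Z).
\]
We do not assume that $\pi_1(Y)$ respects the product decomposition, or that $W$ is Kobayashi hyperbolic.

\subsection{Nondegenerate maps}
Theorem \ref{mainthm} has no analogue for the Kodaira dimension. By \cite{BL}, a simply connected projective elliptic surface with a section is dominated by $\CC^2$, even when its Kodaira dimension is one. So a nondegenerate map $\wt Y\to X$ does not force $\kappa(Y)\geq\kappa(X)$.

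\subsection{Non-K\"ahler manifolds}
The Inoue surfaces of \cite{In} have Kodaira dimension $-\infty$, have no non-constant meromorphic functions, and are covered by $\DD\times\CC$. The same manifold covers the product of a curve of genus two and an elliptic curve. So both conjectures fail for general compact complex manifolds.

\section{Kodaira dimension: proof of Theorem \ref{kodthm}}\label{proofkod}

Corollary \ref{maincor} will reduce the theorem to special manifolds. To treat those, we first show that bounded pluricanonical forms on an abelian cover see no more than the Kodaira dimension.

\begin{lemma}\label{boundedkappa}
Let $S$ be a compact K\"ahler manifold, and let $M\to S$ be a Galois covering with free abelian group. Let $s_0,\dots,s_N$ be nonzero bounded holomorphic $m$-canonical forms on $M$. If $[s_0:\dots:s_N]$ has generic rank $k\geq0$, then $\kappa(S)\geq k$.
\end{lemma}

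\begin{proof}
By Lemma \ref{spectral}, $V^0(mK_S)$ is non-empty. By Theorem \ref{wang}(iii) it contains a torsion point, so $\kappa(S)\geq0$. After replacing the $s_j$ by powers and modifying $S$, we may assume that $h^0(mK_S)>0$ and that the Iitaka fibration is holomorphic.

Let $F$ be a very general Iitaka fiber, and let $\tau$ span $H^0(F,mK_F)$. If $P\in V^0(mK_F)$ is torsion, a power of a nonzero section of $K_F^{\otimes m}\otimes P$ is proportional to a power of $\tau$. So the section has the same divisor as $\tau$, and $P$ is trivial. By Theorem \ref{wang}(iii), $V^0(mK_F)=\{\OO_F\}$.

A component of the preimage of $F$ in $M$ is a free abelian cover of $F$. By Lemma \ref{spectral}, every bounded $m$-canonical form on it is invariant, hence a multiple of $\tau$. So $[s_0:\dots:s_N]$ is constant on it, and $k\leq\kappa(S)$.
\end{proof}

Next we describe the pushforward of a pluricanonical measure to the Albanese torus. For projective manifolds the first part of the proof is contained in \cite{CP, HPS}. The integrability argument is that of \cite{ST}.

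\begin{lemma}\label{haar}
Let $S$ be a compact K\"ahler manifold with $\kappa(S)\geq0$, whose Albanese map $a\colon S\to A$ is a fibration. There is a quotient torus $\pi\colon A\to B$ with the following properties.
\begin{enumerate}
\item[(i)] $B$ is projective. For $H$ ample on $B$ and $l$ large and divisible, $lK_S-(\pi a)^*H$ is effective.
\item[(ii)] For $\sigma_0,\dots,\sigma_N\in H^0(S,mK_S)$, the measure $a_*(\sum|\sigma_j|^2)^{1/m}$ has density $\rho\circ\pi$, with $\rho\in L^{1+\varepsilon}(B)$ for some $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $F$ be a compact K\"ahler manifold with $\kappa(F)=0$, let $\alpha\colon F\to T$ be its Albanese map, and let $0\neq\tau\in H^0(F,mK_F)$. We claim that
\begin{equation}\label{eqhaar}
\alpha_*|\tau|^{2/m}\ \text{ is a Haar measure on } T.
\end{equation}
We may assume that $\mathrm{div}\,\tau$ has simple normal crossing support. By Theorem \ref{wang}(ii) and (i), $\alpha$ is a fibration whose very general fiber has Kodaira dimension zero. So $\alpha_*K_F^{\otimes m}$ has rank one.

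Suppose that $\tau$ fails to generate this sheaf along a prime divisor $P$. Then $\tau$ vanishes on every prime divisor that dominates $P$. For small rational $\delta>0$, the divisor $P$ therefore occurs in $\Delta(\alpha,\delta\,\mathrm{div}\,\tau)$. This contradicts Theorem \ref{wang}(i), since $\kappa(K_F+\delta\,\mathrm{div}\,\tau)=0$. So $\tau$ generates outside codimension two. The function $u$ of Theorem \ref{wang}(iv) then extends to a plurisubharmonic function on $T$, which must be constant. This proves \eqref{eqhaar}.

Now modify $S$ so that its Iitaka fibration is holomorphic; this affects neither assertion. By Theorem \ref{wang}(ii), a very general Iitaka fiber $F$ maps onto a translate of a subtorus $A_0\subset A$. This subtorus is determined by the image of $H_1(F)$, so it is independent of $F$. Put $B=A/A_0$. The map $\pi a$ factors through the Iitaka fibration. So $B$ is Moishezon, hence projective, and (i) follows.

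The restrictions of the $\sigma_j$ to $F$ are multiples of a single form $\tau$. By \eqref{eqhaar} and Fubini's theorem, the measure in (ii) is invariant under $A_0$. So its density has the form $\rho\circ\pi$.

For the integrability, let $n=\dim S$ and $q=\dim A$. Fix a K\"ahler form $\omega$ on $S$ and a flat one $\omega_A$ on $A$, and write $a^*\omega_A^q\wedge\omega^{n-q}=\theta\,\omega^n$. The density at a regular value $z$ is at most a constant times $\int_{S_z}\theta^{-1}\omega^{n-q}$. The smooth fibers $S_z$ all have the same volume, so H\"older's inequality gives
\[
\int_A(\rho\circ\pi)^{1+\varepsilon}\,\omega_A^q\leq \mathrm{const}\cdot\int_S\theta^{-\varepsilon}\,\omega^n .
\]
Locally, $\theta$ is comparable to a sum of squared moduli of holomorphic functions, not all zero. So the last integral is finite for small $\varepsilon$.
\end{proof}

\begin{proposition}\label{specialcase}
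Let $S_1$ and $S_2$ be special compact K\"ahler manifolds with virtually abelian fundamental groups. If $\wt S_1$ and $\wt S_2$ are bimeromorphic, then $\kappa(S_1)=\kappa(S_2)$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to assume that $\kappa(S_2)\geq0$ and to prove that $\kappa(S_1)\geq\kappa(S_2)$. Passing to finite \'etale covers, we may assume that both fundamental groups are free abelian. The Albanese maps $a_i\colon S_i\to A_i$ are then fibrations inducing isomorphisms on $\pi_1$. So they lift to proper surjective maps $\wt a_i\colon\wt S_i\to\wt A_i$ with connected fibers.

On a common modification of $\wt S_1$ and $\wt S_2$, both maps are the Remmert reduction. Hence $\wt a_2=\Phi\circ\wt a_1$ for a biholomorphism $\Phi\colon\wt A_1\to\wt A_2$, which need not be affine. From now on we identify pluricanonical forms on $\wt S_1$ and on $\wt S_2$.

Let $\pi\colon A_2\to B$ be given by Lemma \ref{haar}, put $r=\dim B$, and let $\phi\colon\wt A_1\to B$ be the map induced by $\pi\circ\Phi$. Use linear coordinates on the tori, and call those on $\wt A_1$ $z=(z_1,\dots,z_q)$. Let $J$ be the Jacobian determinant of $\Phi$; it has no zeros. Choose a set $I$ of $r$ indices such that the minor $J_I=\det(\partial\phi/\partial z_I)$ is not identically zero. (If $r=0$, put $J_I=1$.)

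Let $H$ be very ample on $B$, with basis of sections $y_0,\dots,y_N$. Choose $l$ such that $|lK_{S_2}|$ has image of dimension $\kappa(S_2)$, and such that $lK_{S_2}-(\pi a_2)^*H$ has a nonzero section $s$. Put $m=2l$. We claim that, for every $\tau\in H^0(S_2,lK_{S_2})$, the holomorphic $m$-canonical form
\[
\eta_\tau=(J_I/J)^m\,\tau\,s\,y_0
\]
is bounded on the cover $\wt S_1\to S_1$. Since $\eta_\tau/\eta_{\tau'}=\tau/\tau'$, the proposition then follows from Lemma \ref{boundedkappa}.

To prove the claim, put $\sigma_j=\tau sy_j$, and let $\rho$ be as in Lemma \ref{haar}(ii). The pushforward of $(\sum|\sigma_j|^2)^{1/m}$ to $\wt A_1$ has density $|J|^2\,\rho\circ\phi$. Take a point of $S_1$ where $a_1$ is a submersion, and complete $z$ to a chart $(z,t)$ around it. On any lift of this chart, write $\sigma_j=h_j\,(dz\wedge dt)^{\otimes m}$. For almost every $z$ we then have
\[
\int|h(z,t)|^{2/m}\,d\lambda(t)\leq|J(z)|^2\,\rho(\phi(z)).
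\]
Put $g=(J_I/J)^mh$. The function $|h|^{2/m}$ is plurisubharmonic. So the mean value inequality in $t$ gives, on a smaller chart,
\[
|g(z,t)|^{2/m}\leq c\,|J_I(z)|^2\,\rho(\phi(z)),
\]
with $c$ independent of the lift. Moreover $[g]=\phi$ wherever $g\neq0$, for the embedding of $B$ by the $y_j$.

Now fix $t$ and the coordinates $z_i$ with $i\notin I$. For almost every such choice, Lemma \ref{schwarz} applies in the variables $z_I$, with $\nu$ a fixed multiple of $\rho\,d\lambda$. So $g$ is bounded on a still smaller chart, uniformly over all lifts.

Thus $\eta_\tau$ is bounded over every compact subset of $S_1\smallsetminus Z$, where $Z$ is the critical locus of $a_1$. Each point of $Z$ has a neighborhood covered by analytic discs, lying in one chart, whose boundaries stay in a compact subset of $S_1\smallsetminus Z$. By the maximum principle, $\eta_\tau$ is bounded on all of $\wt S_1$.
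\end{proof}

\begin{proof}[Proof of Theorem \ref{kodthm}]
We may assume that $c_X$ and $c_Y$ are fibrations. Let $M$ be a manifold with proper modifications $M\to\wt X$ and $M\to\wt Y$. By Corollary \ref{maincor}, $\dim C(X)=\dim C(Y)$, and the maps $M\to C(X)$ and $M\to C(Y)$ define the same foliation on a dense open set.

By Sard's theorem, we can choose a point $x$ of this open set at which both modifications are isomorphisms, and whose images in $C(X)$ and $C(Y)$ are very general regular values. The components through $x$ of the two fibers are closed submanifolds of $M$ that agree near $x$. So they are one and the same submanifold $L$.

Let $S_X\subset X$ and $S_Y\subset Y$ be the corresponding fibers of the cores. Then $L$ is a proper modification of a covering of $S_X$, and also of a covering of $S_Y$. Proper modifications of manifolds induce isomorphisms on $\pi_1$. Hence $\wt L$ is a common modification of $\wt S_X$ and $\wt S_Y$.

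By Theorem \ref{abel} and Proposition \ref{specialcase}, $\kappa(S_X)=\kappa(S_Y)$. Theorem \ref{campana}(iv) now gives
\[
\kappa(X)=\kappa(S_X)+\dim C(X)=\kappa(S_Y)+\dim C(Y)=\kappa(Y).\qedhere
\]
\end{proof}

\begin{thebibliography}{Cam04}

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem[BP]{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008), 341--378.

\bibitem[BL]{BL} G. Buzzard and S. Lu, \emph{Algebraic surfaces holomorphically dominable by $\CC^2$}, Invent. Math. \textbf{139} (2000), 617--659.

\bibitem[Cam04]{Cam04} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem[Cam11]{Cam11} F. Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011), 809--934.

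\bibitem[CC14]{CC14} F. Campana and B. Claudon, \emph{Abelianity conjecture for special compact K\"ahler 3-folds}, Proc. Edinb. Math. Soc. \textbf{57} (2014), 55--78.

\bibitem[CC16]{CC16} F. Campana and B. Claudon, \emph{Quelques propri\'et\'es de stabilit\'e des vari\'et\'es sp\'eciales}, Math. Z. \textbf{283} (2016), 581--599.

\bibitem[CP]{CP} J. Cao and M. P\u aun, \emph{Kodaira dimension of algebraic fiber spaces over abelian varieties}, Invent. Math. \textbf{207} (2017), 345--387.

\bibitem[Cho]{Cho} A. Choblet, \emph{Uniformization of compact K\"ahler threefolds of zero Kodaira dimension}, preprint (2026), arXiv:2610.40950.

\bibitem[Gel]{Gel} I. Gelfand, \emph{Zur Theorie der Charaktere der Abelschen topologischen Gruppen}, Mat. Sbornik \textbf{9} (1941), 49--50.

\bibitem[HPS]{HPS} C. Hacon, M. Popa and C. Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. \textbf{712} (2018), 143--195.

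\bibitem[HPR]{HPR} A. H\"oring, T. Peternell and I. Radloff, \emph{Uniformisation in dimension four: towards a conjecture of Iitaka}, Math. Z. \textbf{274} (2013), 483--497.

\bibitem[In]{In} M. Inoue, \emph{On surfaces of class $\mathrm{VII}_0$}, Invent. Math. \textbf{24} (1974), 269--310.

\bibitem[KO]{KO} S. Kobayashi and T. Ochiai, \emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. \textbf{31} (1975), 7--16.

\bibitem[Kol]{Kol} S. Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. \textbf{180} (1998), 69--117.

\bibitem[KP]{KP} P. Kuchment and Y. Pinchover, \emph{Liouville theorems and spectral edge behavior on abelian coverings of compact manifolds}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5777--5815.

\bibitem[Nak]{Nak} N. Nakayama, \emph{Projective algebraic varieties whose universal covering spaces are biholomorphic to $\CC^n$}, J. Math. Soc. Japan \textbf{51} (1999), 643--654.

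\bibitem[OAI]{OAI} OpenAI, \emph{The abelianity conjecture for special compact K\"ahler manifolds}, preprint (23 September 2026), \url{https://github.com/openai/math}.

\bibitem[ST]{ST} J. Song and G. Tian, \emph{Canonical measures and K\"ahler--Ricci flow}, J. Amer. Math. Soc. \textbf{25} (2012), 303--353.

\bibitem[Wang]{Wang} J. Wang, \emph{On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces}, Ann. Fac. Sci. Toulouse Math. \textbf{30} (2021), 813--897.

\end{thebibliography}

\end{document}
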